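\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Area of trapped sets and failure of Weyl's law\\ for expanding maps of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Weyl's law fails for every smooth circle extension of an expanding map of the circle. At frequency $\nu$, the number of Ruelle resonances outside a fixed disk falls short of the Weyl bound $O(\nu)$ by a power of $\log\nu$. The reason is that the trapped set always has zero area. We estimate the area of its neighborhoods, with a rate whose exponent is optimal along a sequence of scales.

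It follows that solenoidal attractors of Jacobian one have singular SRB measures. We also deduce that the zeta function of a hyperbolic Blaschke product has only $o(T^2)$ zeros up to height $T$ in any vertical strip, whereas the fractal Weyl law predicts order $T^2$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Weyl's law counts eigenvalues by a volume in phase space. For resonances, Sjöstrand \cite{Sj} found that the relevant volume is that of a small neighborhood of the \emph{trapped set}, and obtained upper bounds in terms of its dimension. For a Schottky group with limit set of dimension $\delta$, the Selberg zeta function has $O(T^{1+\delta})$ zeros up to height $T$ in any vertical strip \cite{GLZ}. Strain and Zworski \cite{SZ} and Christianson \cite{Ch} proved the same bound for hyperbolic rational maps with Cantor Julia sets. The expectation that such bounds have the correct order is known as the \emph{fractal Weyl law} (\emph{cf.} \cite{LSZ}). It holds for some closed invertible systems, such as compact hyperbolic surfaces and prequantum Anosov maps \cite{FT}, and it fails for certain specially constructed operators \cite{BFRZ}.

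In this paper we decide whether the Weyl bound has the correct order for the basic closed \emph{non-invertible} systems, those built on an expanding map of the circle. It never does.

Let $\T=\R/\Z$. We call $E:\T\to\T$ \emph{expanding} if $E'$ is Lipschitz and $E'>1$. Assume for now that $E$ and $\tau:\T\to\R$ are $C^\infty$. On the Fourier mode of frequency $\nu$ in $y$, the transfer operator of the circle extension $(x,y)\mapsto(E(x),y+\tau(x)/2\pi)$ is
\begin{equation}\label{eq_Lnu}
 f\longmapsto \sum_{E(x')=x}\frac{e^{-i\nu\tau(x')}}{E'(x')}f(x').
\end{equation}
Its non-zero eigenvalues on $C^\infty(\T)$ are the \emph{Ruelle resonances}. Let $\cN(\nu,\varepsilon)$ be the number of those of modulus at least $\varepsilon$, counted with algebraic multiplicity. Up to the reflection $\xi\mapsto-\xi$, the associated map on phase space is
\begin{equation}\label{eq_F}
 F:\T\times\R\to\T\times\R,\qquad F(x,\xi)=\Big(E(x),\frac{\xi+\varphi(x)}{E'(x)}\Big),
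\end{equation}
with $\varphi=\tau'$. Its trapped set is $K=\bigcap_{n\geqslant0}F^n(\T\times[-R,R])$, for any large $R$. The Weyl bound for this model, stated by Faure in \cite[\S~2.4]{Fa} (see also \cite{Ar}, and \cite{AFW} for open maps), is
\[
 \cN(\nu,\varepsilon)\leqslant\frac{\nu}{2\pi}\Leb(K)+o(\nu).
\]
The map $F$ has Jacobian one, so volume considerations do not force $K$ to be small. To our knowledge, it was unknown whether $\Leb(K)$ can be positive, and whether $\cN(\nu,\varepsilon)$ can have order $\nu$. Our first result requires no genericity assumption.

\begin{introthm}[Theorem \ref{thm_ext}]\label{A}
Let $E$ be a smooth expanding map, $\tau$ a smooth function and $\varepsilon>0$. For every $\kappa<1/3$, one has
\[
 \cN(\nu,\varepsilon)=O\big(|\nu|/(\log|\nu|)^{\kappa}\big)\qquad\text{as }|\nu|\to\infty.
\]
For every $\kappa<1$, the same bound holds along a sequence of integers $\nu\to\infty$.
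\end{introthm}

There is a parallel statement for the zeta function of any analytic expanding semiflow over the circle (Theorem \ref{thm_zeta}). We describe here the case of a hyperbolic Blaschke product $B$ of degree at least two. Its Julia set is the unit circle, so $\delta=1$. The zeta function considered in \cite{Ch} is the entire continuation of
\[
 Z_B(s)=\exp\Big(-\sum_{n\geqslant1}\frac1n\sum_{B^n(z)=z,\ |z|=1}\frac{|(B^n)'(z)|^{-s}}{|1-1/(B^n)'(z)|^2}\Big).
\]

\begin{introthm}[Corollary \ref{cor_Bl}]\label{B}
For every $\sigma\in\R$ and $\kappa<1/3$, the function $Z_B$ has $O(T^2/(\log T)^\kappa)$ zeros in the region $\re s\geqslant\sigma$, $|\im s|\leqslant T$. For every $\kappa<1$, the same bound holds along a sequence $T\to\infty$.
\end{introthm}

Blaschke products thus behave differently from cocompact Fuchsian groups, their counterparts in Sullivan's dictionary. Two limits of these results should be kept in mind. The conjectures in \cite{SZ} and \cite{Ch} are made for \emph{Cantor} Julia sets, and we do not decide them. Moreover, our gain is logarithmic, so the weaker assertion that $\cN(\nu,\varepsilon)=\nu^{1+o(1)}$ for typical $\tau$ is not contradicted.

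Both theorems rest on a geometric statement, in which $\varphi$ is any Lipschitz function. Let $K_x\subseteq\R$ be the fiber of $K$ over $x$, and set
\[
 \alpha(r):=\sup_{x\in\T}\big|K_x+[-r,r]\big|,
\]
where $|\cdot|$ denotes Lebesgue measure.

\begin{introthm}[Theorem \ref{thm_area}, Proposition \ref{prop_sharp}]\label{C}
Let $E$ be expanding and $\varphi$ Lipschitz. Write $L=\log(1/r)$. There is a constant $C$ such that:
\begin{enumerate}
\item[(i)] $\alpha(r)\leqslant CL^{-1/3}(\log L)^{2/3}$ for all small $r$; in particular $\Leb(K)=0$;
\item[(ii)] $\alpha(r)\leqslant CL^{-1}(\log L)^3$ along a sequence $r\to0$.
\end{enumerate}
For $E(x)=3x$ and $\varphi(x)=\cos2\pi x$, one has $\alpha(r)\geqslant C^{-1}L^{-1}$ for all small $r$.
\end{introthm}

The maps $(x,\xi)\mapsto(\ell x,\gamma\xi+\varphi(x))$, with $\ell\geqslant2$ an integer and $0<\gamma<1$, define the \emph{solenoidal attractors}. Their SRB measure is singular when $\gamma\ell<1$. Tsujii \cite{Ts} proved that it is generically absolutely continuous when $\gamma\ell>1$; see \cite{AGT} for its regularity and \cite{GPU} for recent results in higher dimension. Theorem \ref{C} settles the remaining value $\gamma\ell=1$: the measure is singular for every Lipschitz $\varphi$.

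\medskip

Let us explain the proof of Theorem \ref{C}. The set $K$ is a union of Lipschitz graphs, which we call leaves. Going around the circle permutes the leaves, and this forces them to cross. Crossings occur at every scale, and each scale makes a definite contribution to the $L^2$ energy of the natural measure on $K$. Hence there are places where the density of this measure exceeds any given $J$. Such a place is described by a finite word. A typical leaf contains this word, and it follows that $K$ has area $O(1/J)$.

The rate depends on how rare the word is. The difficulty is that the energy could come from extremely rare places of extremely high density. We rule this out by following the density at a random crossing point along the scales $\theta,\theta^2,\theta^4,\dots$ (Lemma \ref{lem_key}). This is the central step. It uses no transversality between the leaves.

The closest earlier arguments concern the Favard length of self-similar sets. The principle that a stack of pieces, once it appears, is repeated inside most later pieces is used by Peres and Solomyak \cite{PS} and by Nazarov, Peres and Volberg \cite{NPV}; see \cite{CDT} for a curved version. Lemma \ref{lem_cover} adapts it to our setting. Splitting an energy according to the generation at which two pieces separate is also a standard device, found in \cite{Ts} and \cite{BV}. For the passage to zeta functions, we follow \cite{GLZ} in working on a complex neighborhood of width $1/|\im s|$.

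\subsection*{Structure of the paper}
Section \ref{s1} describes the leaves of $K$ and the measures that they carry. In Section \ref{s2}, we bound from below the probability of a high density; the main result there is Proposition \ref{prop_heavy}. In Section \ref{s3}, we deduce Theorem \ref{C}. Section \ref{s4} bounds the number of resonances in terms of $\alpha$ and proves Theorems \ref{A} and \ref{B}.

The letters $c,C$ denote positive constants which depend only on the system and may change from line to line. We write $a\asymp b$ when $cb\leqslant a\leqslant Cb$.

\section{Expanding maps and their trapped sets}\label{s1}

We fix an expanding map $E$ of degree $\ell\geqslant2$ and a Lipschitz function $\varphi$. We set $\lambda=\min E'>1$ and $\Lambda=\max E'$.

\subsection{Inverse branches and leaves}

After a rotation, $E$ has a lift to $\R$ which fixes $0$. Let $G$ be the inverse of this lift. For $a\in A:=\{0,\dots,\ell-1\}$, set $g_a(x)=G(x+a)$. For a word $w=a_1\cdots a_n$, we define functions on $\R$ by
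\[
 g_w=g_{a_n}\circ\dots\circ g_{a_1},\qquad \xi_w=\sum_{j=1}^n(\varphi\circ g_{w|j})\,g_{w|j}',
\]
where $w|j=a_1\cdots a_j$. One has $\Lambda^{-n}\leqslant g_w'\leqslant\lambda^{-n}$. Summing a geometric series shows that the functions $\log g_w'$ are uniformly Lipschitz on $\R$.

The formula for $\xi_w$ also defines $\xi_\omega$ for infinite words $\omega\in\Omega:=A^{\mathbb N}$. We call $\xi_\omega$ a \emph{leaf}. There is $R\geqslant1$ such that all the $\xi_w$ and $\xi_\omega$ are $R$-Lipschitz and bounded by $R$. Moreover,
\begin{equation}\label{eq_cocycle}
 \xi_{u\omega}(x)=\xi_u(x)+g_u'(x)\,\xi_\omega(g_ux).
\end{equation}
Since $F^n(g_wx,\xi)=(x,\xi_w(x)+g_w'(x)\xi)$, we have $K_x=\{\xi_\omega(x):\omega\in\Omega\}$.

We write $[u]\subseteq\Omega$ for the set of words starting with $u$. We also set $I=[0,1]$ and $I_u=g_u(I)$. For each $n$, the intervals $I_u$, $u\in A^n$, tile $I$. On any fixed bounded interval, $g_u'\asymp|I_u|$.

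Each component of $K_x+[-r,r]$ has length at least $2r$, so
\begin{equation}\label{eq_doubling}
 \alpha(r)\leqslant\alpha(Mr)\leqslant M\alpha(r)\qquad\text{for }M\geqslant1.
\end{equation}

\subsection{Crossing of leaves}

We identify $\omega=a_1a_2\cdots$ with the $\ell$-adic integer $\sum_ja_j\ell^{j-1}$. Then $g_{\omega|j}(x)=G^j(x+\omega^{(j)})$, where $\omega^{(j)}\in\{0,\dots,\ell^j-1\}$ is the residue of $\omega$ modulo $\ell^j$. The functions $\varphi\circ G^j$ and $(G^j)'$ have period $\ell^j$. Hence
\begin{equation}\label{eq_monodromy}
 \xi_\omega(x+1)=\xi_{\omega+1}(x),\qquad g'_{\omega|j}(x+1)=g'_{(\omega+1)|j}(x).
\end{equation}

\begin{lem}\label{lem_cross}
Either all the leaves coincide, or there exist cylinders $U,V\subseteq\Omega$ with different first letters and a compact interval $X_0\subseteq\R$ such that $\xi_\omega-\xi_{\omega'}$ vanishes somewhere on $X_0$ for every $(\omega,\omega')\in U\times V$.
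\end{lem}

\begin{proof}
Let $f$ be the leaf of $000\cdots$. By \eqref{eq_monodromy}, the leaf of $100\cdots$ is $f(\cdot+1)$. Set $\Delta=f(\cdot+1)-f$. If $\Delta\equiv0$, then $\xi_\omega=f$ for all integers $\omega$, and hence for all $\omega$ by density.

Suppose that $\Delta(x_0)\neq0$. For $j$ large, $\Delta$ is uniformly close to a function of period $\ell^j$. It is also Lipschitz. Thus $|\Delta|\geqslant|\Delta(x_0)|/2$ on intervals of a fixed length around all the points of $x_0+\ell^j\Z$. On the other hand, $|\int_0^Y\Delta|\leqslant2R$ for all $Y$. Therefore $\Delta$ takes both signs. The two strict inequalities persist for pairs of words close enough to $(100\cdots,000\cdots)$, and we conclude by the intermediate value theorem.
\end{proof}

When all the leaves coincide, $\alpha(r)=2r$ and the upper bounds of Theorem \ref{C} are trivial. Until the end of Section \ref{s3}, we assume that the second alternative holds.

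\subsection{Measures and densities}

It is classical that $E$ preserves a probability measure with a positive Lipschitz density $\psi$ (see \emph{e.g.} \cite[Chapter 2]{Ba}). The change of variables $(x,\xi)\mapsto(\int_0^x\psi,\xi/\psi(x))$ conjugates $F$ to a map of the same form \eqref{eq_F}, whose base preserves Lebesgue measure. The new base has a Lipschitz derivative, and its inverse branches satisfy $\sum_ag_a'=1$, so it is expanding. By \eqref{eq_doubling}, the function $\alpha$ changes by at most a constant factor. Until the end of Section \ref{s3}, we may and do assume that $\sum_ag_a'=1$.

For $x\in\R$, the formula $m_x[w]=g_w'(x)$ then defines a non-atomic probability measure on $\Omega$. For any Borel set $Y\subseteq\Omega$,
\begin{equation}\label{eq_m}
 m_x(uY)=g_u'(x)\,m_{g_ux}(Y),\qquad m_x\leqslant e^{C|x-y|}m_y.
\end{equation}
Let $dP=dm_x(\omega)\,dx$ on $I\times\Omega$. By \eqref{eq_m} and a change of variables, $P$ is invariant under the map $S(x,a\omega)=(g_ax,\omega)$.

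\begin{defi}
For $h>0$, $x\in\R$ and $\omega\in\Omega$, the \emph{density at scale $h$} is
\[
 \rho_h(x,\omega)=h^{-1}m_x\{\omega':|\xi_{\omega'}(x)-\xi_\omega(x)|\leqslant h\}.
\]
We define $\beta_h(x,\omega)\leqslant\rho_h(x,\omega)$ in the same way, counting only those $\omega'$ whose first letter differs from that of $\omega$. Finally, we set $p(h,J)=P(\rho_h>J)$.
\end{defi}

Note that $\rho_h\leqslant1/h$. By \eqref{eq_monodromy}, the laws of $\rho_h(x,\cdot)$ and $\beta_h(x,\cdot)$ under $m_x$ are $1$-periodic in $x$.

We sort the words $\omega'$ according to the length $j$ of their common prefix with $\omega$. By \eqref{eq_cocycle} and \eqref{eq_m}, this gives, for $z=(x,\omega)\in I\times\Omega$,
\begin{equation}\label{eq_split}
 \rho_r(z)=\sum_{j\geqslant0}\beta_{r_j(z)}(S^jz),\qquad\text{where } r_j(z):=\frac{r}{g'_{\omega|j}(x)}.
\end{equation}

\section{Probability of a high density}\label{s2}

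In this section we obtain lower bounds for $p(h,J)$. We first study one term of \eqref{eq_split}, and then add up the scales.

\subsection{The density at a crossing point}

The next lemma shows that crossings give $\beta_h$ a definite mean. If high densities are rare, this mean survives truncation.

\begin{lem}\label{lem_key}
There exist $c_0,C_1>0$ such that the following holds for all $h\in(0,1)$.
\begin{enumerate}
\item[(i)] One has $\int\beta_h\,dP\geqslant c_0$.
\item[(ii)] Let $J\geqslant1$ and $\varepsilon=\sup_{h'\geqslant h}p(h',J)$. If $C_1J^2\varepsilon\log(2+\log(1/h))\leqslant1$, then
\[
 \int\min(\beta_h,C_1J)\,dP\geqslant c_0.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $U,V,X_0$ be as in Lemma \ref{lem_cross}, and let $X$ be a compact interval containing $I$ and $X_0+[-1,1]$. Set $m=m_0$. Fix $D\geqslant1$ such that $m_x\leqslant Dm_y$ for all $x,y\in X$. For $(\omega,\omega')\in U\times V$, let $x_*=x_*(\omega,\omega')$ be the smallest zero of $\xi_\omega-\xi_{\omega'}$ in $X_0$. It is a lower semicontinuous function of the pair, and
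\begin{equation}\label{eq_near}
 |\xi_\omega(x)-\xi_{\omega'}(x)|\leqslant2R|x-x_*|.
\end{equation}
Let $M\geqslant2R$ be a large constant, depending only on the system. For $\theta\in(0,1)$, set
\[
 \cG_\theta=\{(\omega,\omega')\in U\times V:\rho_{M\theta}(x_*,\omega)\leqslant2DJ\}.
\]
With $J$ and $\varepsilon$ as in (ii), we claim that
\begin{equation}\label{eq_step}
 (m\otimes m)(\cG_\theta\setminus\cG_{\theta^2})\leqslant CJ^2\varepsilon\qquad\text{whenever }h\leqslant\theta^2<1.
\end{equation}
The first three steps prove this claim.

\smallskip
\emph{Step 1: light words.} Let $W$ be the set of words $u$ such that $|I_u|\leqslant\theta$, while no proper prefix of $u$ has this property. The cylinders $[u]$, $u\in W$, partition $\Omega$, and $\theta/\Lambda\leqslant|I_u|\leqslant\theta$.

The intervals $I_u$, $u\in W$, have bounded overlap. Indeed, if two of them have a common interior point, they are of the form $I_u$ and $I_{vu}$. Then $|I_{vu}|\leqslant C\lambda^{-|v|}|I_u|$, which bounds the length $|v|$.

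For $x\in I$, let $H_x=\{u\eta:u\in W,\ \rho_{M\theta}(g_ux,\eta)>J\}$. By \eqref{eq_m},
\[
 \int_Im_x(H_x)\,dx=\sum_{u\in W}\int_{I_u}m_y\{\rho_{M\theta}(y,\cdot)>J\}\,dy\leqslant C\varepsilon.
\]
We can therefore fix $x_0\in I$ with $m(H_{x_0})\leqslant C\varepsilon$. We call the words outside $H_{x_0}$ \emph{light}. This property does not refer to any crossing point. In proving \eqref{eq_step}, we may discard the pairs for which $\omega'$ is not light.

\smallskip
\emph{Step 2: light words do not concentrate.} We show that for all $u\in W$, $x\in X$ and $\xi\in\R$,
\begin{equation}\label{eq_light}
 m\{\omega'\in[u]\text{ light}:|\xi_{\omega'}(x)-\xi|\leqslant2R\theta^2\}\leqslant D^2MJ\theta\,m[u].
\end{equation}
Suppose that this set contains a word $u\eta_0$, and let $u\eta$ be any of its elements. As $g_u'\asymp\theta$ on $X$, the relation \eqref{eq_cocycle} gives $|\xi_\eta(g_ux)-\xi_{\eta_0}(g_ux)|\leqslant C\theta$. The point $y_0=g_ux_0$ is within $C\theta$ of $g_ux$. Hence $|\xi_\eta(y_0)-\xi_{\eta_0}(y_0)|\leqslant M\theta$ if $M$ is large enough. Since $u\eta_0$ is light, these words $\eta$ have $m_{y_0}$-measure at most $JM\theta$. Applying \eqref{eq_m} at $x_0$ yields \eqref{eq_light}.

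\smallskip
\emph{Step 3: proof of \eqref{eq_step}.} For $x\in X$ and $\omega\in U$, let $Y(x,\omega)$ be the set of light $\omega'$ such that $(\omega,\omega')\in\cG_\theta\setminus\cG_{\theta^2}$ and $|x-x_*(\omega,\omega')|\leqslant\theta^2$. By Fubini's theorem, the pairs which remain to be estimated have measure
\begin{equation}\label{eq_fub}
 \frac1{2\theta^2}\int_X\int_Um(Y(x,\omega))\,dm(\omega)\,dx.
\end{equation}
Suppose that $Y(x,\omega)$ is not empty, and let $x_*$ be the crossing point of $\omega$ with one of its elements. We draw two conclusions.

First, $\rho_{M\theta^2}(x_*,\omega)>2DJ$. A leaf within $M\theta^2$ of $\xi_\omega$ at $x_*$ is within $2M\theta^2$ of it at $x$. Hence
\begin{equation}\label{eq_bad}
 \rho_{2M\theta^2}(x,\omega)>J.
\end{equation}

Second, by \eqref{eq_near}, every $\omega'\in Y(x,\omega)$ satisfies $|\xi_{\omega'}(x)-\xi_\omega(x)|\leqslant2R\theta^2$. Two leaves from the same cylinder $[u]$, $u\in W$, differ by at most $C\theta$ on $X$. So if $[u]$ meets $Y(x,\omega)$, all its leaves are within $M\theta$ of $\xi_\omega$ at $x_*$, again for $M$ large enough. Since $\rho_{M\theta}(x_*,\omega)\leqslant2DJ$, these cylinders have total $m$-measure at most $2D^2MJ\theta$. Summing \eqref{eq_light} over them gives $m(Y(x,\omega))\leqslant CJ^2\theta^2$.

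By periodicity, the set of $(x,\omega)\in X\times\Omega$ satisfying \eqref{eq_bad} has measure at most $C\varepsilon$. Thus \eqref{eq_fub} is at most $CJ^2\varepsilon$, which proves \eqref{eq_step}.

\smallskip
\emph{Step 4: conclusion.} For $\theta\geqslant1/2$ we have $\rho_{M\theta}\leqslant1$, so $\cG_\theta=U\times V$. We apply \eqref{eq_step} to $\theta=h^{1/2},h^{1/4},\dots$, stopping as soon as $\theta\geqslant1/2$. This takes at most $C\log(2+\log(1/h))$ steps. Under the assumption of (ii), with $C_1$ large, $\cG_h$ therefore has at least half the measure of $U\times V$.

Let $\cG=U\times V$ in case (i), and $\cG=\cG_h$ in case (ii). Set
\[
 b(x,\omega)=h^{-1}m\{\omega':(\omega,\omega')\in\cG,\ |x-x_*(\omega,\omega')|\leqslant h/(2R)\}.
\]
Then
\[
 \int_X\int_\Omega b\,dm\,dx=\frac{(m\otimes m)(\cG)}R\geqslant\frac{m(U)m(V)}{2R}.
\]
Since $U$ and $V$ have different first letters, \eqref{eq_near} gives $b\leqslant D\beta_h$. By periodicity, this proves (i).

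In case (ii), suppose that $b(x,\omega)>0$, and let $x_*$ be a corresponding crossing point. A leaf within $h$ of $\xi_\omega$ at $x$ is within $2h\leqslant Mh$ of it at $x_*$. Hence $\beta_h(x,\omega)\leqslant2D^2MJ$. For $C_1\geqslant2D^2M$ we obtain $b\leqslant D\min(\beta_h,C_1J)$, and (ii) follows in the same way.
\end{proof}

\subsection{Summation over scales}

\begin{prop}\label{prop_heavy}
There exist $c,C>0$ with the following properties.
\begin{enumerate}
\item[(i)] For every large $J$, there is $h\in[e^{-CJ},1]$ such that $p(h,J)\geqslant c/(J^2\log J)$.
\item[(ii)] For every large $n$, there is $J\geqslant cn$ such that $p(\Lambda^{-n},J)\geqslant n/(J\log^2J)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $r=\Lambda^{-n}$, and set $h_i=\Lambda^ir$ for $0\leqslant i<n$. Given measurable functions $0\leqslant b_i\leqslant\beta_{h_i}$, define
\[
 Q(z)=\sum_{i=0}^{n-1}\ \sum_{j\,:\,h_i\leqslant r_j(z)<\Lambda h_i}b_i(S^jz).
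\]
As $\beta_{h_i}\leqslant\Lambda\beta_h$ for $h\in[h_i,\Lambda h_i)$, the identity \eqref{eq_split} gives $Q\leqslant\Lambda\rho_r$. Since $r_{j+1}\geqslant\lambda r_j$, each inner sum has at most $C$ terms.

If $y$ is the first coordinate of $S^jz$, then $r_j(z)=r(E^j)'(y)$. For fixed $y$, the sequence $r(E^j)'(y)$ starts at $r$ and has successive ratios in $[\lambda,\Lambda]$, so it meets every interval $[h_i,\Lambda h_i)$. By the invariance of $P$,
\begin{equation}\label{eq_Q}
 \int Q\,dP=\sum_i\int b_i(y,\omega)\,\#\{j:h_i\leqslant r(E^j)'(y)<\Lambda h_i\}\,dP\geqslant\sum_i\int b_i\,dP.
\end{equation}

Let us prove (i). Take $n=\lceil2\Lambda J/c_0\rceil$ and $\varepsilon=\sup_{h\geqslant r}p(h,J)$. Suppose that
\[
 C_1J^2\varepsilon\log(2+n\log\Lambda)\leqslant1.
\]
Then Lemma \ref{lem_key} (ii) applies at every scale $h_i$. With $b_i=\min(\beta_{h_i},C_1J)$, we have $Q\leqslant CnJ$ everywhere, and $Q\leqslant\Lambda J$ on the set $\{\rho_r\leqslant J\}$. Hence \eqref{eq_Q} gives
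\[
 c_0n\leqslant\Lambda J+CnJ\varepsilon\leqslant c_0n/2+Cn/J,
\]
which is impossible for large $J$. So $\varepsilon\geqslant c/(J^2\log J)$. As $p(h,J)=0$ for $h>1$, this proves (i).

For (ii), take $b_i=\beta_{h_i}$. By \eqref{eq_Q} and Lemma \ref{lem_key} (i),
\[
 \int_0^\infty p(r,J)\,dJ=\int\rho_r\,dP\geqslant2c_1n,\qquad\text{where }c_1=\frac{c_0}{2\Lambda}.
\]
If we had $p(r,J)<n/(J\log^2J)$ for all $J\geqslant c_1n$, the left-hand side would be at most $c_1n+n/\log(c_1n)$. This is a contradiction for large $n$.
\end{proof}

\section{Size of the trapped set}\label{s3}

We now turn a high density at one scale into an efficient covering of every fiber $K_x$ at a smaller scale.

\subsection{A covering lemma}

\begin{lem}\label{lem_cover}
There is $C>0$ such that, if $J\geqslant2$, $0<h\leqslant1$ and $p(h,J)>0$, then
\[
 \alpha(r)\leqslant\frac CJ\qquad\text{whenever}\quad\log\frac1r\geqslant\frac{C\log(2/h)\log J}{p(h,J)}.
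\]
\end{lem}

\begin{proof}
Write $p=p(h,J)$, and let $n\geqslant1$ be the least integer with $\lambda^{-n}\leqslant h$. For $v\in A^n$, set $x_v=g_v(0)$ and
\[
 \mu_v=\sum_{w\in A^n}g_w'(x_v)\,\delta_{\xi_w(x_v)}.
\]
For $y\in I_v$, $w\in A^n$ and $\omega\in\Omega$, we have
\begin{equation}\label{eq_freeze}
 |\xi_{w\omega}(y)-\xi_w(x_v)|\leqslant2Rh,\qquad g_w'(y)\asymp g_w'(x_v).
\end{equation}
Divide $\R$ into the cells $[ih,(i+1)h)$, $i\in\Z$. Let $H_v$ be the union of the cells of $\mu_v$-mass at least $c_2Jh$, where $c_2$ is a small constant. We call the block $vw$ \emph{heavy} if $\xi_w(x_v)\in H_v$.

We first show that heavy blocks have probability at least $cp$. Suppose that $y\in I_v$ and $\rho_h(y,w\omega)>J$. By \eqref{eq_freeze}, the interval of radius $(4R+1)h$ around $\xi_w(x_v)$ has $\mu_v$-mass at least $cJh$. Among the boundedly many cells which meet it, take one of largest mass. If $c_2$ is small, this cell lies in $H_v$. Its mass is at least that of the cell containing $\xi_w(x_v)$, and it can arise in this way from only boundedly many cells. Consequently,
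\[
 m_y\{\rho_h(y,\cdot)>J\}\leqslant C\mu_v(H_v)\qquad\text{for }y\in I_v.
\]
Integrating in $y$ gives $p\leqslant C\sum_v|I_v|\mu_v(H_v)$. Therefore, for every $x\in I$,
\begin{equation}\label{eq_blocks}
 \sum_{vw\text{ heavy}}m_x[vw]\geqslant c\sum_v|I_v|\mu_v(H_v)\geqslant c_3p.
\end{equation}

Now fix $x\in I$. Let $k=\lceil\log J/(c_3p)\rceil$ and $r\leqslant\Lambda^{-2nk}$. We cut the first $2nk$ letters of each $\omega\in\Omega$ into $k$ blocks of length $2n$.

By \eqref{eq_m} and \eqref{eq_blocks}, the words with no heavy block have $m_x$-measure at most $(1-c_3p)^k\leqslant1/J$. For a word $u$ of length $2nk$, the $r$-neighborhood of $\{\xi_\omega(x):\omega\in[u]\}$ has measure at most $(2R+2)m_x[u]$, by \eqref{eq_cocycle}. So these words contribute at most $C/J$ to $|K_x+[-r,r]|$.

Every other word starts with $uvw$, where $vw$ is its first heavy block. Fix $u$ and $v$, and let $y=g_{uv}(x)\in I_v$. By \eqref{eq_freeze}, all the points $\xi_{w\omega}(y)$ with $vw$ heavy lie within $2Rh$ of $H_v$. This set consists of at most $\mu_v(H_v)/(c_2Jh)$ cells. We now apply \eqref{eq_cocycle} and note that $r\leqslant h\,g'_{uv}(x)$. The $r$-neighborhood of the corresponding points $\xi_{uvw\omega}(x)$ thus has measure at most
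\[
 \frac CJ\,g'_{uv}(x)\,\mu_v(H_v)\leqslant\frac CJ\sum_{w\,:\,vw\text{ heavy}}m_x[uvw].
\]
The cylinders $[uvw]$ which occur here are pairwise disjoint, so the sum over $u$ and $v$ is at most $C/J$. As $nk\leqslant C\log(2/h)\log J/p$, the lemma follows.
\end{proof}

\subsection{Decay of the area}

\begin{thm}\label{thm_area}
Let $E$ be expanding and $\varphi$ Lipschitz, and write $L=\log(1/r)$. Then $\alpha(r)\leqslant CL^{-1/3}(\log L)^{2/3}$ for all small $r$, and $\alpha(r)\leqslant CL^{-1}(\log L)^3$ along a sequence $r\to0$.
\end{thm}

\begin{proof}
By Proposition \ref{prop_heavy} (i) and Lemma \ref{lem_cover}, for every large $J$ one has $\alpha(r)\leqslant C/J$ as soon as $L\geqslant CJ^3\log^2J$. Taking $J=cL^{1/3}(\log L)^{-2/3}$ gives the first bound.

By Proposition \ref{prop_heavy} (ii) and Lemma \ref{lem_cover}, there are arbitrarily large $J$ such that $\alpha(r)\leqslant C/J$ for $L=CJ\log^3J$. This gives the second bound.
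\end{proof}

In particular, every fiber of $K$ has measure zero. Any measure carried by $K$, such as the SRB measure of $F$, is therefore singular.

\subsection{An example}

The exponent $1$ in the second bound cannot be increased. This follows from the usual $L^2$ argument for Kakeya sets (\emph{cf.} \cite{Co}).

\begin{prop}\label{prop_sharp}
If $E(x)=3x$ and $\varphi(x)=\cos2\pi x$, then $\alpha(r)\geqslant c/\log(1/r)$ for all small $r$.
\end{prop}

\begin{proof}
Here $\xi_\omega(x)=\sum_{j\geqslant1}3^{-j}\cos(2\pi3^{-j}(x+\omega^{(j)}))$, and $m_x$ does not depend on $x$. Let $\Delta=\xi_\omega-\xi_{\omega'}$, where the first letters differ, and consider the vector $(\Delta,3\Delta'/2\pi)$. The term $j=1$ contributes a vector of norm $1/\sqrt3$. The other terms contribute at most $1/3$ and $1/12$ to the two coordinates. The norm is thus always at least $1/5$.

As $\Delta'$ and $\Delta''$ are uniformly bounded, $I$ splits into boundedly many intervals on each of which $|\Delta|\geqslant1/10$ or $|\Delta'|\geqslant1/10$. Hence $|\{x\in I:|\Delta(x)|\leqslant h\}|\leqslant Ch$, and $\int\beta_h\,dP\leqslant\min(C,1/h)$. By \eqref{eq_split}, we get $\int\rho_{2r}\,dP\leqslant C\log(1/r)$.

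The function $f(x,\xi)=(2r)^{-1}m_x\{\omega:|\xi_\omega(x)-\xi|\leqslant r\}$ has integral $1$ on $I\times\R$. It vanishes outside a set of area at most $\alpha(r)$, and $\iint f^2\leqslant\int\rho_{2r}\,dP$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\section{Counting resonances}\label{s4}

In this section $E$ and $\tau$ are smooth and $\varphi=\tau'$. We no longer assume that $E$ preserves Lebesgue measure. For large $t$, we study the operator
\[
 \cL f(x)=\sum_{E(y)=x}e^{it\tau(y)}a(y)f(y),
\]
where the amplitude $a$ ranges over a fixed bounded subset of $C^\infty(\T)$. Negative values of $t$ are covered by replacing $\tau$ with $-\tau$, which does not change $\alpha$.

We set
\[
 N=\Big\lfloor\frac{\log t}{(\log\log t)^2}\Big\rfloor,\qquad r=r(t)=\lambda^{-N/2}.
\]
Thus $1/r$ and all the quantities $C^N$ are $t^{o(1)}$.

\begin{lem}\label{lem_rates}
For $\kappa<1/3$, one has $\alpha(r(t))=O((\log t)^{-\kappa})$. For $\kappa<1$, there are arbitrarily large $T$ such that $\alpha(r(t))\leqslant(\log T)^{-\kappa}$ for all $t\geqslant\sqrt T$.
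\end{lem}

\begin{proof}
The first assertion follows directly from Theorem \ref{thm_area}. For the second, choose $\gamma>1$ with $\gamma\kappa<1$. Let $e^{-L}$ belong to the sequence of that theorem, and define $T$ by $\log T=L^\gamma$. If $L$ is large and $t\geqslant\sqrt T$, then $r(t)\leqslant e^{-L}$. Hence $\alpha(r(t))\leqslant CL^{-1}\log^3L\leqslant L^{-\gamma\kappa}$.
\end{proof}

\subsection{Approximation by operators of finite rank}

Let $e_k(x)=e^{2\pi ikx}$, and let $\Pi$ be the orthogonal projection onto the span of the $e_k$ with $|k|\leqslant t/r$.

\begin{lem}\label{lem_rank}
One can write $\cL^N\Pi=\mathcal A+\mathcal E$, where $\mathcal A$ has rank at most $n_t:=\lceil Ct\alpha(r)\rceil$ and $\|\mathcal E\|_{L^2\to C^m}\leqslant C_{m,M}t^{-M}$ for all $m$ and $M$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{eq_LN}
 \cL^Nf=\sum_{w\in A^N}e^{it\tau_w}a_w\,f\circ g_w,\qquad\tau_w=\sum_{j=1}^N\tau\circ g_{w|j},\quad a_w=\prod_{j=1}^Na\circ g_{w|j},
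\end{equation}
and $\tau_w'=\xi_w$. The usual distortion estimates give $|\partial^jg_w|\leqslant C_jg_w'$ and $|\partial^j\tau_w|\leqslant C_j$ for $j\geqslant1$, and $|\partial^ja_w|\leqslant C_jC^N$ for $j\geqslant0$.

Let $q=\lceil1/r\rceil$. Choose smooth functions $\chi,\tilde\chi$ supported in $(-1,1)$, with $\sum_{l\in\Z}\chi(\cdot-l)=1$ and $\tilde\chi\chi=\chi$. Set $\chi_l(x)=\chi(qx-l)$, and define $\tilde\chi_l$ likewise. We expand $\chi_lf$ in a Fourier series of period $2/q$. For smooth $f$ on $\T$, this gives
\[
 f=\sum_{l=0}^{q-1}\ \sum_{\eta\in\pi q\Z}c_{l,\eta}(f)\,\tilde\chi_le^{i\eta x},\qquad c_{l,\eta}(f)=\frac q2\int_\R\chi_lf\,e^{-i\eta x}\,dx,
\]
where each term is viewed as a function on $\T$. To define $\mathcal A$, we apply this expansion to $\cL^N\Pi f$ and keep only the terms with
\[
 \dist(\eta/t,K_{l/q})\leqslant C_2r,\qquad C_2=4R+4\pi.
\]
The points $\eta/t$ are spaced by $\pi q/t\leqslant r$. By \eqref{eq_doubling}, at most $Ct\alpha(r)/q$ terms are kept for each $l$. This gives the bound on the rank.

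Consider a discarded pair $(l,\eta)$, and let $|k|\leqslant t/r$. The coefficient $c_{l,\eta}(\cL^Ne_k)$ is a sum of $\ell^N$ integrals $\frac q2\int\chi_la_we^{it\Phi}\,dx$, with
\[
 \Phi'=\xi_w+2\pi kg_w'/t-\eta/t.
\]
Recall that $g_w'\leqslant r^2$. On the support of $\chi_l$, the sum of the first two terms is therefore within $(2R+2\pi)r$ of $K_{l/q}$. It follows that
\[
 |\Phi'|\geqslant\tfrac12\dist(\eta/t,K_{l/q})\geqslant cr(1+|\eta|/t).
\]
The higher derivatives of $\Phi$ are uniformly bounded. Integrating by parts $M$ times, we obtain
\[
 |c_{l,\eta}(\cL^Ne_k)|\leqslant C_MC^N\big(r^2(t+|\eta|)\big)^{-M}.
\]
Since $M$ is arbitrary, summing over $k$, $l$ and $\eta$ gives the bound on $\mathcal E$.
\end{proof}

\subsection{Circle extensions}

\begin{thm}\label{thm_ext}
Let $\varepsilon>0$. For $|\nu|$ large enough, $\cN(\nu,\varepsilon)\leqslant C|\nu|\,\alpha(r(|\nu|))$. Consequently, Theorem \ref{A} holds.
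\end{thm}

\begin{proof}
Up to the sign of $\tau$, the operator \eqref{eq_Lnu} is $\cL$ with $t=|\nu|$ and $a=1/E'$. Thus $a_w=g_w'$. Let $\mathcal V$ be the sum of the generalized eigenspaces of the resonances of modulus at least $\varepsilon$. It is a finite-dimensional invariant subspace of $C^\infty(\T)$ (\emph{cf.} \cite[Theorem 1 and \S~2.4]{Fa}). Let $d=\cN(\nu,\varepsilon)$ be its dimension.

Choose $m$ with $\lambda^{-m/4}<\varepsilon$, and consider the Hilbert norm
\[
 \|f\|_m^2=\sum_k(1+|k|/t)^{2m}|\hat f(k)|^2.
\]
Applying $(t^{-1}\partial)^m$ to a term of \eqref{eq_LN} gives a combination of the functions $((t^{-1}\partial)^jf)\circ g_w$, $0\leqslant j\leqslant m$, with coefficients bounded by $C_mg_w'\lambda^{-Nj}$. Since $\sum_wg_w'\leqslant C$, the Cauchy--Schwarz inequality gives $\|\sum_wg_w'|f\circ g_w|\|_{L^2}\leqslant C\|f\|_{L^2}$ for every $f$. Hence
\[
 \|\cL^Nf\|_m^2\leqslant C_m\sum_k(1+r^2|k|/t)^{2m}|\hat f(k)|^2.
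\]
In this norm we therefore have $\|\cL^N\|\leqslant C_m$ and $\|\cL^N(1-\Pi)\|\leqslant C_mr^m$. By Lemma \ref{lem_rank}, $\cL^N$ is within $C_mr^m$ of an operator of rank at most $n_t$.

Suppose that $d\geqslant2n_t$. All but at most $n_t$ of the singular values of $\cL^N|_{\mathcal V}$ are bounded by $C_mr^m$, so
\[
 \varepsilon^{Nd}\leqslant|\det\cL^N|_{\mathcal V}|\leqslant C_m^d\,r^{m(d-n_t)}\leqslant\big(C_m\lambda^{-Nm/4}\big)^d.
\]
This is impossible for large $t$. Thus $d<2n_t$, which is the required bound because $t\alpha(r)\geqslant2tr\geqslant1$. Theorem \ref{A} now follows from Lemma \ref{lem_rates}, taking $\nu=\lfloor T\rfloor$ for its second assertion.
\end{proof}

\subsection{Zeros of zeta functions}

Assume that $E$, $\tau$ and a weight $a_0$ are real-analytic, and that $\tau>0$. For $\re s$ large, set
\[
 Z(s)=\exp\Big(-\sum_{n\geqslant1}\frac1n\sum_{E^n(x)=x}\frac{\prod_{j=0}^{n-1}(a_0e^{-s\tau})(E^jx)}{1-1/(E^n)'(x)}\Big).
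\]
For $a_0=1/E'$, this is the dynamical determinant of the suspension semiflow of $E$ with roof function $\tau$. Note that $Z(s)\to1$ uniformly as $\re s\to+\infty$.

Let $\cH_h$ be the space of $1$-periodic holomorphic functions on $\{|\im z|<h\}$ which are square integrable over a period, for the normalized area measure. We use Ruelle's theorem (\cite{Ru}; see also \cite{BN}): for all small $h$, the transfer operator with weight $a_0e^{-s\tau}$ is of trace class on $\cH_h$, and its Fredholm determinant $\det(1-\cL)$ is the entire continuation of $Z(s)$.

\begin{thm}\label{thm_zeta}
Let $\sigma\in\R$. For every $\kappa<1/3$, the number of zeros of $Z$ in the region $\re s\geqslant\sigma$, $|\im s|\leqslant T$, counted with multiplicity, is $O(T^2/(\log T)^\kappa)$. For every $\kappa<1$, the same bound holds along a sequence $T\to\infty$.
\end{thm}

\begin{proof}
We first show that, for $\re s$ in a compact set and $t=|\im s|$ large,
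\begin{equation}\label{eq_growth}
 \log|Z(s)|\leqslant Ct\big(\alpha(r(t))+(\log t)^{-2}\big).
\end{equation}
Up to the sign of $\tau$ in the phase, the transfer operator is $\cL$ with $a=a_0e^{-(\re s)\tau}$. Take $h=1/t$, and fix $\gamma\in(1,\lambda)$. The branches $g_a$ map the strip $|\im z|<\gamma h$ injectively into the strip $|\im z|<h$, on which the weight is uniformly bounded. A change of variables shows that $\cL:\cH_h\to\cH_{\gamma h}$ has norm at most $C$.

The $e_k$ form an orthogonal basis of $\cH_h$, with $\|e_k\|^2=\sinh(4\pi kh)/(4\pi kh)$. The inclusion $\cH_{\gamma h}\subseteq\cH_h$ is thus diagonal, with entries at most $e^{-c|k|/t}$. Let $\Pi_0$ be the projection onto the modes $|k|\leqslant t\log t$, and let $\mathfrak s_j$ denote singular values. On $\cH_h$, we obtain
\begin{equation}\label{eq_apriori}
 \mathfrak s_j(\cL)\leqslant Ce^{-cj/t},\qquad\|(1-\Pi_0)\cL\|\leqslant Ct^{-c}.
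\end{equation}
It follows that $\cL^{N+1}=\Pi_0\cL^N\Pi_0\cL+O(C^Nt^{-c})$.

For large $t$, we have $\Pi_0=\Pi\Pi_0$. Moreover, $\|f\|_{L^2(\T)}\leqslant\|f\|_{\cH_h}$ and $\|\Pi_0f\|_{\cH_h}\leqslant t^{2\pi}\|f\|_{L^2(\T)}$. Lemma \ref{lem_rank} therefore gives
\[
 \mathfrak s_{n_t+1}(\cL^{N+1})\leqslant C^Nt^{-c}.
\]

Let $z_1,z_2,\dots$ be the eigenvalues of $\cL$, in order of decreasing modulus. By Weyl's inequality, the product of the $j$ largest eigenvalues of a compact operator is bounded in modulus by the product of its $j$ largest singular values \cite[Chapter 1]{Si}. Applied to $\cL^{N+1}$ with $j=2n_t$, it gives
\[
 |z_{2n_t}|\leqslant Ct^{-c/(2N+2)}\leqslant(\log t)^{-3}.
\]
Applied to $\cL$, together with \eqref{eq_apriori}, it gives $|z_j|\leqslant Ce^{-cj/t}$ for all $j$. We split the sum over $j$ at $2n_t$ and at $t\log t$, and find
\[
 \log|Z(s)|\leqslant\sum_j|z_j|\leqslant Cn_t+t(\log t)^{-2}+Ct^{1-c}.
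\]
This proves \eqref{eq_growth}.

Choose $\sigma_0>\sigma$ such that $|Z|\geqslant1/2$ for $\re s\geqslant\sigma_0$. We apply Jensen's formula on disks of a fixed large radius centered at $\sigma_0\pm in$. For large $n$, the number of zeros with $\re s\geqslant\sigma$ and $n\leqslant|\im s|\leqslant n+1$ is then at most
\[
 Cn\Big((\log n)^{-2}+\sup_{t\geqslant n/2}\alpha(r(t))\Big).
\]
The values $n\leqslant2\sqrt T$ contribute $O(T)$ in total. For $2\sqrt T<n\leqslant T$ we use Lemma \ref{lem_rates}, and summing over $n$ gives both assertions.
\end{proof}

\begin{cor}\label{cor_Bl}
Theorem \ref{B} holds.
\end{cor}

\begin{proof}
A hyperbolic Blaschke product whose Julia set is the unit circle has an attracting fixed point in the unit disk. After a conjugation, which does not change $Z_B$, this point is $0$. Then $|B'|>1$ on the circle, so the relation $B(e^{2\pi ix})=e^{2\pi iE(x)}$ defines an analytic expanding map $E$. The multiplier of $B$ at a point $e^{2\pi ix}$ of period $n$ is the real number $(E^n)'(x)>1$.

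Take $\tau=\log E'$ and $a_0=1$. Expanding one factor $(1-1/(E^n)'(x))^{-1}$ in a geometric series gives
\[
 Z_B(s)=\prod_{k\geqslant0}Z(s+k).
\]
The product converges locally uniformly, and only finitely many of its factors have zeros in $\re s\geqslant\sigma$. Each of them has at most as many zeros as $Z$ in the region $\re s\geqslant\sigma$, $|\im s|\leqslant T$. We conclude by Theorem \ref{thm_zeta}.
\end{proof}

\end{document}
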